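# Quadratic bounds for the cup product on the first cohomology of a compact Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler $n$-fold of irregularity $q$ without Albanese fibrations. Causin and Pirola bounded the kernel of the cup product $\phi:\bigwedge^2H^1(X,\mathbb C)\to H^2(X,\mathbb C)$ for $q\le 2n$ and for $(n,q)=(2,5)$. We prove $\dim\ker\phi\le 3q(q-n)/n$ for all $q\ge n\ge2$. Thus the rank of $\phi$ grows quadratically in $q$, whereas the known lower bounds are linear. For surfaces without pencils of genus at least two, the Castelnuovo–de Franchis inequality $p_g\ge 2q-3$ becomes $p_g>q^2/4$. We also sharpen the Causin–Pirola bound for $q=2n$, obtaining the optimal value for surfaces.

## 1. Introduction

Let $X$ be a connected compact Kähler manifold of dimension $n\ge2$. Put $V=H^0(X,\Omega^1_X)$ and $q=\dim V>0$. Write $r^{k,0}$ and $r^{1,1}$ for the ranks of the product maps
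$$\phi^{k,0}:\textstyle\bigwedge^kV\to H^{k,0}(X),\qquad \phi^{1,1}:V\otimes\overline V\to H^{1,1}(X).$$
The cup product $\phi$ has rank $2r^{2,0}+r^{1,1}$.

For $q\ge n$, we say that $X$ has *no Albanese fibration* if any $n$ linearly independent elements of $V$ have nonzero wedge product. See [Ca] for the geometric meaning. For a surface, the condition says that there is no fibration onto a curve of genus at least two.

### Previous results

**Theorem (Causin–Pirola [CP]).** *Suppose that $X$ has no Albanese fibration.*

1. *If $q\le 2n-1$, then $\phi$ is injective.*
2. *If $q=2n=2^c(2b+1)$, then $\dim\ker\phi\le 2c+3$.*
3. *If $n=2$ and $q=5$, then $\dim\ker\phi\le14$.*

They remark that no good general bound seems to be known for $q>2n$. Under the same hypothesis, the best bounds I know are the following.

- $r^{k,0}\ge k(q-k)+1$ for $k\le n$ (Castelnuovo–de Franchis, Catanese [Ca]).
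- $h^{2,0}\ge 2(n-1)q-\binom{2n-1}{2}$ for $q\ge2n$ (González-Alonso [GA]).
- For surfaces, $h^{1,1}\ge3q-2$, and $h^{1,1}\ge 3q-1$ for odd $q$ (Lazarsfeld–Popa [LP]). Also $h^{1,1}\ge4q-3$ for $q=2^k+1$ (Causin–Mendes Lopes–Pirola [CMP]).
- For surfaces, $p_g\ge2q-2$ if $q=5$ (Mendes Lopes–Pardini–Pirola [MPP]) or $q\ge6$ (Du–Ling [DL], December 2026).

Further inequalities under stronger hypotheses appear in [LP, Lo]. For fixed $n$, all these bounds grow linearly in $q$.

### New results

For a subspace $W\subset V$, let $\operatorname{rk}W$ be the dimension of its image in $T_x^*X$ at a general point $x$. For an integer $2\le d\le n$, consider the condition
$$\operatorname{rk}W\ \ge\ \frac dq\,\dim W\qquad\text{for all }W\subset V. \tag{$S_d$}$$
If $X$ has no Albanese fibration, then $\operatorname{rk}W=\min(n,\dim W)$, so $(S_n)$ holds.

**Theorem A.** *Suppose that $X$ satisfies $(S_d)$; for example, that $X$ has no Albanese fibration and $d=n$. Then*
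$$r^{k,0}\ge\binom dk\Big(\frac qd\Big)^k\quad(1\le k\le d),\qquad r^{1,1}\ge 1+\frac{d-1}{d+1}(q+1)^2.$$
*Consequently*
$$\dim\ker\phi\ \le\ (q-d)\Big(\frac qd+\frac{2(q+1)}{d+1}\Big)\ \le\ \frac{3q(q-d)}d .$$

The exponents of $q$ in the rank bounds are optimal, since $r^{k,0}\le\binom qk$ and $r^{1,1}\le q^2$.

Under $(S_d)$ the constant in the bound for $r^{k,0}$ is optimal too. Take a product of $d$ curves of genus $g\ge1$ and filter $V$ by the factors. A subspace $W$ has at least $(\dim W)/g$ nonzero graded pieces, and forms representing different pieces are independent at a general point. So $(S_d)$ holds, and $r^{k,0}=\binom dk g^k$. Here $\dim\ker\phi=(q-d)(2q+d)/d$, within a factor $3/2$ of our bound.

**Theorem B.** *Let $X$ be a compact Kähler surface with $q\ge3$ and no fibration onto a curve of genus at least two. Then*
$$p_g\ge r^{2,0}>\frac{q^2}4,\qquad h^{1,1}\ge r^{1,1}\ge1+\frac{(q+1)^2}3 .$$

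The first inequality recovers the bound of [DL] for $q=6$ and is stronger for every $q\ge7$. The value $r^{2,0}=\lfloor q^2/4\rfloor+1$ is attained for $q=3$ by the symmetric square of a genus three curve, and for $q=4$ by Schoen's surfaces [Sc]. For $q=7$ the bound is $13$, and the Stover surface has $r^{2,0}=14$ [DR].

**Theorem C.** *Suppose that $X$ has no Albanese fibration and $q=2n=2^c(2b+1)$. Then*
$$\dim\ker\phi\le\begin{cases}2c+1,& c\equiv0,3\pmod 4,\\ 2c+2,& c\equiv2\pmod4,\\ 2c+3,& c\equiv1\pmod4.\end{cases}$$
*For $n=2$ the bound is $6$, and it is attained by Schoen's surfaces.*

For Schoen's surfaces, [CMR, §2] gives $\dim\ker\phi\in\{6,7\}$. For minimal surfaces with $q=4$ and $p_g=5$, the papers [BNP, CP] give $K_X^2\in\{16,17\}$. Theorem C settles both alternatives.

**Corollary D.** *Every minimal surface of general type with $q=4$ and $p_g=5$ has $K_X^2=16$.*

Finally, Amorós [Am] proved that in any presentation of a non-fibred Kähler group the relations outnumber the generators by at least $4q-7$. We obtain a quadratic bound under a weaker hypothesis.

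**Corollary E.** *Let $\Gamma$ be a Kähler group with $b_1(\Gamma)=2q\ge4$ that does not surject onto the fundamental group of a compact Riemann surface of genus greater than $q/2$. Then $b_2(\Gamma)\ge(5q^2+4q+8)/6$. Every presentation of $\Gamma$ with $g$ generators and $s$ relations satisfies $s-g\ge(5q^2-8q+8)/6$.*

Thus we extend the Causin–Pirola theorem to all $(n,q)$, and we strictly improve its part 2 unless $c\equiv1\pmod 4$. We do not improve parts 1 and 3.

### Method

We choose a flat metric on the Albanese torus for which the orthogonal projections onto the tangent spaces of $X$ average to a scalar. Each of these projections is itself a semipositive $(1,1)$-form, so the Khovanskii–Teissier inequalities apply to it. Averaging them bounds a second moment, and hence a rank.

The choice of metric follows ideas of Kempf–Ness [KN] and Bourguignon–Li–Yau [BLY]. Forster [Fo] used a similar normalization to bound ranks of matrices. For Theorem C we use commutators of Lefschetz operators, in the spirit of Looijenga–Lunts [LL], and Verbitsky's application of Wirtinger's inequality [Ve].

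## 2. A balanced measure on the Grassmannian

Assume $(S_d)$. Let $a:X\to\operatorname{Alb}X$ be the Albanese map and put $E=V^*$. We identify $\bigwedge^\bullet H^1(X,\mathbb C)$ with the constant forms on $E$. Fix a Kähler form $\eta$ on $X$. For a constant $2d$-form $u$, put
$$\theta(u)=\int_Xa^*u\wedge\eta^{n-d}.$$

We use the Khovanskii–Teissier inequality in the following form. If $\alpha,\beta$ are nef classes on $X$ and $\gamma$ is a product of $n-2$ nef classes, then
$$(\alpha\beta\gamma)^2\ge(\alpha^2\gamma)(\beta^2\gamma). \tag{1}$$
For Kähler classes this follows from the mixed Hodge–Riemann relations [DN], and the nef case is a limit.

Let $\omega$ be a positive constant $(1,1)$-form. Since $\operatorname{rk}V\ge d$, we have $\theta(\omega^d)>0$. Choose coordinates $E=\mathbb C^q$ with $\omega=i\sum dz_j\wedge d\bar z_j$. For a $q\times q$ matrix $A$, write
$$\alpha_A=i\sum_{j,k} A_{jk}\,dz_k\wedge d\bar z_j.$$

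Let $\mathcal G$ be the compact space of orthogonal projections of rank $d$ in $\mathbb C^q$. For $P\in\mathcal G$, let $\operatorname{ev}_P(u)$ be the ratio of the restrictions of $u$ and $\omega^d$ to $\operatorname{im}P$. Expanding $\operatorname{ev}_P((\omega+t\alpha_A)^d)=\det(I+tPAP)$ gives
$$\binom dk\operatorname{ev}_P(\alpha_A^k\wedge\omega^{d-k})=\operatorname{tr}(\wedge^kP\cdot\wedge^kA). \tag{2}$$

**Lemma 1.** *There is a probability measure $\mu$ on $\mathcal G$ such that, for all $u$,*
$$\frac{\theta(u)}{\theta(\omega^d)}=\int\operatorname{ev}_P(u)\,d\mu(P). \tag{3}$$

*Proof.* Take an $\eta$-unitary frame at $x\in X$. The ratio $(a^*u\wedge\eta^{n-d})/\eta^n$ at $x$ is a positive constant times the sum of the ratios $a^*u|_T/\eta^d|_T$ over the coordinate $d$-planes $T\subset T_xX$. As a functional of $u$, such a ratio is zero if $da|_T$ is not injective. Otherwise it is a positive multiple of $\operatorname{ev}_P$, where $\operatorname{im}P=da(T)$.

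The functionals $\operatorname{ev}_P$ form a compact set and all take the value $1$ on $\omega^d$. So the convex cone they generate is closed, and it contains the integral $\theta$. Evaluating at $\omega^d$ gives the normalization. ∎

Give the real space of Hermitian matrices the inner product $\operatorname{tr}(AB)$. On it define the self-adjoint operator
$$Q_P(A)=\operatorname{tr}(PA)P-PAP .$$
To any probability measure $\mu$ on $\mathcal G$ we attach the operators
$$R_k=\int\wedge^kP\,d\mu(P),\qquad Q=\int Q_P\,d\mu(P).$$

**Lemma 2.** *A measure satisfying (3) has the following properties, for $1\le k\le d$.*

- (i) $\operatorname{rank}R_k\le r^{k,0}$.
- (ii) $\operatorname{rank}Q\le r^{1,1}$.
- (iii) *For every positive semidefinite matrix $A$,*
$$\operatorname{tr}(R_k\cdot\wedge^kA)\le\binom dk\Big(\frac{\operatorname{tr}(R_1A)}d\Big)^k.$$

*Proof.* (i) Let $\psi\in\ker\phi^{k,0}\subset(\bigwedge^kE)^*$ and put $u=i^{k^2}\psi\wedge\bar\psi\wedge\omega^{d-k}$. Then $\theta(u)=0$, while $\operatorname{ev}_P(u)$ is a positive constant times $|\psi\circ\wedge^kP|^2$. Hence $\psi\circ\wedge^kP=0$ almost everywhere, and $\psi\circ R_k=0$.

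(ii) We have $\operatorname{tr}(Q_P(A)A)=2\operatorname{tr}(\wedge^2P\cdot\wedge^2A)$. By (2), (3) and polarization,
$$\operatorname{tr}(Q(A)B)=d(d-1)\,\frac{\theta(\alpha_A\wedge\alpha_B\wedge\omega^{d-2})}{\theta(\omega^d)}.$$
So $Q(A)=0$ whenever $\alpha_A\in\ker\phi^{1,1}$. This kernel is defined over $\mathbb R$, which gives (ii).

(iii) By continuity we may assume that $A$ is positive definite. The numbers $s_k=\theta(\alpha_A^k\wedge\omega^{d-k})/\theta(\omega^d)$ are then positive, and $s_0=1$. The classes of $a^*\alpha_A$, $a^*\omega$ and $\eta$ are nef, so (1) gives $s_k^2\ge s_{k-1}s_{k+1}$. Hence $s_k\le s_1^k$. Finally $\operatorname{tr}(R_k\cdot\wedge^kA)=\binom dks_k$ by (2) and (3). ∎

We now vary $\omega$. Fix a reference Hermitian metric on $V$. Let $\mathcal P\cong SL_q(\mathbb C)/SU(q)$ be the space of positive constant $(1,1)$-forms of determinant one with respect to it.

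**Lemma 3.** *The function $F(\omega)=\log\theta(\omega^d)$ is bounded below on $\mathcal P$.*

*Proof.* Write $\omega=\sum e^{t_j}\,i\beta_j\wedge\bar\beta_j$, where $\beta=(\beta_j)$ is a unitary basis of $V$, $t_1\ge\dots\ge t_q$ and $\sum t_j=0$. Then
$$\theta(\omega^d)=d!\sum_{|J|=d}e^{t_J}m_J(\beta),\qquad t_J=\sum_{j\in J}t_j,\qquad m_J(\beta)=\theta\Big(\prod_{j\in J}i\beta_j\wedge\bar\beta_j\Big). \tag{4}$$
Here $m_J(\beta)\ge0$, with strict inequality exactly when $\bigwedge_{j\in J}\beta_j\ne0$ on $X$.

Call $J$ *good* if $|J\cap\{1,\dots,j\}|\ge dj/q$ for all $j$. For good $J$, summation by parts gives
$$t_J=\sum_{j<q}(t_j-t_{j+1})\Big(|J\cap\{1,\dots,j\}|-\frac{dj}q\Big)\ge0.$$

Given $\beta$, let $J$ consist of the first $d$ indices $j$ at which $\operatorname{rk}\langle\beta_1,\dots,\beta_j\rangle$ increases. Then $m_J(\beta)>0$, and $J$ is good by $(S_d)$. Thus $\sum_{J\text{ good}}m_J(\beta)$ is a positive continuous function on the compact space of unitary bases. By (4), its minimum is a lower bound for $\theta(\omega^d)/d!$. ∎

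**Proposition 4.** *There is a probability measure on $\mathcal G$ that satisfies (i)–(iii) and has $R_1=\frac dqI$.*

*Proof.* Use coordinates adapted to $\omega\in\mathcal P$ as above. The tangent vectors to $\mathcal P$ at $\omega$ are the $\alpha_A$ with $A$ Hermitian and traceless. The invariant Riemannian metric $\operatorname{tr}(A^2)$ is complete.

For any measure satisfying (3), the derivative of $F$ in the direction $\alpha_A$ is $\operatorname{tr}(R_1A)$, by (2). Since $\operatorname{tr}R_1=d$,
$$|\nabla F(\omega)|=\big\|R_1-\tfrac dqI\big\|. \tag{5}$$

Fix $\omega_0\in\mathcal P$. By Lemma 3, for each integer $m\ge1$ the function $F+\frac1m\operatorname{dist}(\cdot,\omega_0)$ attains its minimum at some $\omega_m$. There $|\nabla F|\le1/m$.

Choose coordinates adapted to $\omega_m$ and a measure $\mu_m$ on $\mathcal G$ given by Lemma 1. A subsequence of $(\mu_m)$ converges weakly to a probability measure $\mu$, and the associated operators converge. Conditions (i)–(iii) are closed, so they hold for $\mu$. By (5), $R_1=\frac dqI$. ∎

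## 3. Proof of Theorem A

Take the measure of Proposition 4. For $P\in\mathcal G$ we have $\operatorname{tr}(R_1P)=d^2/q$. Apply (iii) with $A=P$ and integrate over $P$:
$$\operatorname{tr}(R_k^2)=\int\operatorname{tr}(R_k\cdot\wedge^kP)\,d\mu(P)\le\binom dk\Big(\frac dq\Big)^k. \tag{6}$$
Also $\operatorname{tr}R_k=\binom dk$. By (i) and the Cauchy–Schwarz inequality,
$$r^{k,0}\ge\operatorname{rank}R_k\ge\frac{(\operatorname{tr}R_k)^2}{\operatorname{tr}(R_k^2)}\ge\binom dk\Big(\frac qd\Big)^k. \tag{7}$$

To treat $Q$, extend it complex-linearly to all matrices. The operator $A\mapsto BAC$ has trace $\operatorname{tr}B\operatorname{tr}C$, and $A\mapsto\operatorname{tr}(BA)C$ has trace $\operatorname{tr}(BC)$. Therefore $\operatorname{tr}Q_P=d-d^2$, and
$$\operatorname{tr}(Q_PQ_{P'})=2(\operatorname{tr}PP')^2-2\operatorname{tr}(PP'PP')=4\operatorname{tr}(\wedge^2P\cdot\wedge^2P').$$
Integrating and using (6), we get
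$$\operatorname{tr}Q=-d(d-1),\qquad\operatorname{tr}(Q^2)=4\operatorname{tr}(R_2^2)\le\frac{2d^3(d-1)}{q^2}.$$

Moreover $Q(I)=(d-1)R_1=\frac{d(d-1)}qI$. Let $\lambda_1,\dots,\lambda_m$ be the nonzero eigenvalues of $Q$ on $I^\perp$, with multiplicity. Removing the eigenvalue of $I$ from the two traces gives
$$\sum\lambda_j=-\frac{d(d-1)(q+1)}q,\qquad\sum\lambda_j^2\le\frac{d^2(d-1)(d+1)}{q^2}.$$
By Cauchy–Schwarz, $m\ge\frac{d-1}{d+1}(q+1)^2$. By (ii), $r^{1,1}\ge m+1$.

The two rank bounds can be rewritten as
$$\dim\ker\phi^{2,0}\le\frac{q(q-d)}{2d},\qquad\dim\ker\phi^{1,1}\le\frac{2(q+1)(q-d)}{d+1}.$$
Adding twice the first to the second bounds $\dim\ker\phi$. The last inequality of the theorem follows from $\frac{q+1}{d+1}\le\frac qd$, which holds because $q\ge d$. ∎

*Proof of Corollary E.* Write $\Gamma=\pi_1(X)$. The hypothesis excludes $\dim X=1$.

If $\operatorname{rk}W=1$ and $\dim W\ge2$, the Castelnuovo–de Franchis theorem (see [Ca]) gives a map with connected fibres from $X$ onto a curve of genus at least $\dim W$. It is surjective on fundamental groups, so $\dim W\le q/2$. For all other $W$, the inequality in $(S_2)$ is automatic. Theorem A with $d=2$ gives
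$$\operatorname{rank}\phi\ge\frac{q^2}2+1+\frac{(q+1)^2}3=\frac{5q^2+4q+8}6.$$
Since $\phi$ factors through $H^2(\Gamma,\mathbb C)$, this bounds $b_2(\Gamma)$ from below. The last assertion follows from the standard inequality $s-g\ge b_2(\Gamma)-b_1(\Gamma)$. ∎

## 4. Proof of Theorem B

Here $n=d=2$. By Theorem A, it remains to exclude $r^{2,0}=q^2/4$. Suppose that this equality holds.

**Step 1: equality in the Hodge index theorem.** In (4), the function $m_{\{1,2\}}(\beta)$ is everywhere positive, so it has a positive lower bound. Also $t_1+t_2\ge\frac{q-2}{q-1}t_1$. Thus $F$ tends to $+\infty$ at infinity in $\mathcal P$, and it attains its minimum at some $\omega$.

Let $X^\circ$ be the dense open set where $da$ is injective. For $x\in X^\circ$, let $P_x$ be the orthogonal projection onto $da(T_xX)$. The image $\mu$ of the measure $a^*\omega^2/\theta(\omega^2)$ under $x\mapsto P_x$ satisfies (3). By (5) it has $R_1=\frac2qI$, so (6) and (7) apply to it.

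Our assumption forces equality in (6) for $k=2$. Hence equality holds in (iii) for $A=P_x$, for almost every and therefore every $x\in X^\circ$. This says that the class of $a^*(\alpha_{P_x}-\frac2q\omega)$, which is orthogonal to $a^*\omega$, has square zero. Since $\int_Xa^*\omega^2>0$, this class vanishes by the Hodge index theorem.

Let $N$ be the space of complex matrices $A$ with $\alpha_A\in\ker\phi^{1,1}$. We have shown that $P_x-\frac2qI\in N$ for all $x\in X^\circ$.

**Step 2: polarization.** On a coordinate ball $U\subset X^\circ$, let $u,v$ be the two partial derivatives of $a$, viewed as column vectors. The skew matrix $\xi_x=uv^t-vu^t$ depends holomorphically on $x$, and $\xi_x\xi_x^*$ is a positive multiple of $P_x$. So
$$\xi\zeta^*-\tfrac1q\operatorname{tr}(\xi\zeta^*)\,I\in N \tag{8}$$
when $\xi=\zeta=\xi_x$.

A function on $U\times U$ that is holomorphic in the first variable, antiholomorphic in the second, and zero on the diagonal vanishes identically. Hence (8) holds for all $\xi,\zeta$ in the span $S$ of the $\xi_x$, $x\in U$.

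**Step 3: a dimension count.** The space $N$ contains no matrix of rank one. Indeed, suppose that $\beta\wedge\bar\gamma$ is exact, with $\beta,\gamma\in V$ nonzero. Multiplying by its conjugate and integrating gives $\beta\wedge\gamma=0$. So $\gamma$ is proportional to $\beta$. But $\int_X i\beta\wedge\bar\beta\wedge\eta>0$, a contradiction.

After a unitary change of coordinates, $S$ contains $\xi_0=e_1e_2^t-e_2e_1^t$. Then $S=\mathbb C\xi_0\oplus S_0$, where $S_0=\{\zeta\in S:\zeta_{12}=0\}$. Let $M$ be the space of upper right $2\times(q-2)$ blocks of elements of $S_0$.

For $\zeta\in S_0$, the matrix $\xi_0\zeta^*$ is traceless and has the same rank as the block of $\zeta$. It lies in $N$ by (8). So $M$ contains no matrix of rank one.

The $2\times(q-2)$ matrices of rank at most one form a closed algebraic cone of codimension $q-3$. Therefore $\dim M\le q-3$. The annihilator of $M$ then has dimension at least $q-1$. By the same count it contains a nonzero tensor $\beta\otimes\gamma$ with $\beta\in\langle dz_1,dz_2\rangle$ and $\gamma\in\langle dz_3,\dots,dz_q\rangle$.

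The form $\beta\wedge\gamma$ annihilates both $S_0$ and $\xi_0$. So its pullback vanishes on $U$, and hence on $X$. As $\beta$ and $\gamma$ are independent, this contradicts the hypothesis on $X$. ∎

## 5. Proof of Theorem C

For $m=2^{4e+f}(2l+1)$ with $0\le f\le3$, let $\rho(m)=8e+2^f$ be the Radon–Hurwitz number. We allow $m$ to be half an odd integer, in which case $\rho(m)=0$. We use the following theorem.

**Theorem (Adams–Lax–Phillips [ALP]).** *A real vector space of real symmetric $n\times n$ matrices whose nonzero elements are all invertible has dimension at most $\rho(n/2)+1$.*

Since $n/2=2^{c-2}(2b+1)$, the bound in Theorem C is exactly
$$\dim\ker\phi\le\rho(n/2)+5. \tag{9}$$

Put $\kappa=\dim\ker\phi^{1,1}$. We need these facts from [CP, Corollary 2.1.3, and Proposition 2.2.5 with its proof]:

- every nonzero real element of $\ker\phi^{1,1}$, and every nonzero element of $\ker\phi^{2,0}$, is nondegenerate;
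- $\kappa\le2c+1$ and $\dim\ker\phi^{2,0}\le1$.

If $\ker\phi^{2,0}=0$, then (9) follows. So assume that $\ker\phi^{2,0}=\mathbb C\sigma$, where $\sigma$ is a complex symplectic form on $E$. We must prove
$$\kappa\le\rho(n/2)+3.$$

Take $d=n$, so that $\theta(u)=\int_Xa^*u$. Since $\dim_{\mathbb R}E=4n$, this is a functional on forms of middle degree. For $T\in\operatorname{End}_{\mathbb R}(E)$, let $D_T$ be the derivation of the algebra of constant forms that acts on $1$-forms by $\ell\mapsto\ell\circ T$. Put
$$\mathfrak g=\{T\in\operatorname{End}_{\mathbb R}(E):\theta\circ D_T=0\}.$$
This is the Lie algebra of the stabilizer of $\theta$. It contains multiplication by $i$, because $\theta(u)$ depends only on the $(n,n)$-part of $u$.

**Lemma 5.** *Let $A,B\in\ker\phi$ be real $2$-forms, with $A$ nondegenerate. Write $B(v,w)=A(v,Tw)$. If $\operatorname{tr}_{\mathbb R}T=0$, then $T\in\mathfrak g$.*

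*Proof.* Choose real bases $(e_j)$ and $(f_j)$ of $E$ with $A(e_j,f_k)=\delta_{jk}$. Put $\Lambda=\frac12\sum\iota_{f_j}\iota_{e_j}$, and let $L_B$ be multiplication by $B$. In terms of the dual bases, $\iota_{e_j}B=f_j^*\circ T$ and $\iota_{f_j}B=-e_j^*\circ T$. The Leibniz rule gives
$$[L_B,\Lambda]=D_T-\tfrac12\operatorname{tr}_{\mathbb R}T. \tag{10}$$

The case $B=A$ of this identity shows that $L_A$ and $\Lambda$ generate an action of $\mathfrak{sl}_2$ whose weight zero space consists of the $2n$-forms. In any finite-dimensional representation of $\mathfrak{sl}_2$, the raising and lowering operators have the same image in weight zero. Since $\theta\circ L_A=0$, it follows that $\theta\circ\Lambda=0$. Also $\theta\circ L_B=0$. Now (10) gives $\theta\circ D_T=0$. ∎

The real $(1,1)$-forms on $E$ are the imaginary parts of Hermitian forms, taken to be linear in the first variable. Every Hermitian form can be written uniquely as
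$$h_C(v,w)=\sigma(v,Cw)$$
with $C$ antilinear. Let $\mathcal C$ be the real vector space of those $C$ for which $h_C$ is Hermitian and $\operatorname{Im}h_C\in\ker\phi$. It has dimension $\kappa$, and its nonzero elements are invertible. Hermitian symmetry gives
$$\sigma(v,C^2w)=\overline{h_C(Cw,v)}=-\overline{\sigma(Cv,Cw)}. \tag{11}$$

**Lemma 6.** *For every nonzero $C\in\mathcal C$, the operator $C^2$ is a positive real scalar.*

*Proof.* An antilinear map has real trace zero. Lemma 5, with $A=\operatorname{Im}\sigma$ and $B=\operatorname{Im}h_C$, gives $C\in\mathfrak g$. Hence $iC=\frac12[i,C]$ and $iC^2=\frac12[iC,C]$ also lie in $\mathfrak g$.

By (11), the form $\sigma(\cdot,C^2\cdot)$ is alternating. Therefore
$$\tau:=D_{iC^2}\,\sigma=2i\,\sigma(\cdot,C^2\cdot),$$
and $\tau$ has type $(2,0)$. For every $(2n-2)$-form $u$,
$$\theta(\tau\wedge u)=\theta\big(D_{iC^2}(\sigma\wedge u)\big)-\theta(\sigma\wedge D_{iC^2}u)=0.$$
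Take $u=\bar\tau\wedge\omega^{n-2}$ with $\omega$ positive. Since $a^*\omega$ is Kähler on a dense open set, we get $a^*\tau=0$. So $\tau\in\mathbb C\sigma$, and $C^2$ is a scalar. This scalar is nonzero, and it is real because it commutes with $C$.

Suppose that it is negative, and rescale so that $C^2=-1$. Then $i$, $C$ and $iC$ define an action of the quaternions on $E$. All three lie in $\mathfrak g$, so the group $Sp(1)$ of unit quaternions preserves $\theta$.

Choose an $Sp(1)$-invariant Euclidean metric on $E$. Let $\omega_1$ and $\omega_2$ be its Kähler forms for the complex structures $i$ and $C$. They are conjugate under $Sp(1)$, so $\theta(\omega_1^n)=\theta(\omega_2^n)$.

Where $da$ is injective, put $E_x=da(T_xX)$. The form $\omega_1^n/n!$ restricts to the volume form of $E_x$. By Wirtinger's inequality, the restriction of $\omega_2^n/n!$ is at most the volume form, with equality only if $CE_x=E_x$. Since the integrals agree, $CE_x=E_x$ for all such $x$.

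The map $x\mapsto E_x$ is holomorphic, while $C$ acts antiholomorphically on the complex Grassmannian. So this map is locally constant. As $q>n$, some nonzero holomorphic $1$-form then vanishes on an open subset of $X$, which is impossible. ∎

We can now prove (9), and we may assume $\kappa\ge3$. By Lemma 6, $C\mapsto C^2$ is a positive definite quadratic form on $\mathcal C$. An orthonormal basis $C_1,\dots,C_\kappa$ consists of anticommuting antilinear involutions. By (11),
$$\sigma(C_jv,C_jw)=-\overline{\sigma(v,w)}. \tag{12}$$

Put $Z=iC_1C_2$ and $\mathcal C'=\langle C_3,\dots,C_\kappa\rangle_{\mathbb R}$. The operator $Z$ is a complex-linear involution. It commutes with $C_1$ and anticommutes with every element of $\mathcal C'$. So each nonzero $C\in\mathcal C'$ exchanges the eigenspaces $E_+$ and $E_-$ of $Z$, and both have complex dimension $n$.

By (12), $\sigma(Zv,Zw)=-\sigma(v,w)$. Hence $E_+$ and $E_-$ are Lagrangian, and $\sigma$ pairs them perfectly. It follows that $h_C$ is nondegenerate on $E_+$ for every nonzero $C\in\mathcal C'$.

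The space $W=\{v\in E_+:C_1v=v\}$ is a real form of $E_+$, of real dimension $n$. For $C\in\mathcal C'$, equation (12) gives
$$h_C(C_1v,C_1w)=-\sigma(C_1v,C_1Cw)=\overline{h_C(v,w)}.$$
Thus $h_C|_W$ is a real symmetric form, nondegenerate whenever $C\ne0$. The Adams–Lax–Phillips theorem gives $\kappa-2\le\rho(n/2)+1$. This proves (9).

Finally, Schoen's surfaces have $q=4$, $b_2=22$ and no fibration onto a curve of genus at least two [Sc; CMR, §2]. For them $\dim\ker\phi\ge28-22=6$, so the bound for $n=2$ is attained. ∎

*Proof of Corollary D.* Barja, Naranjo and Pirola [BNP] proved that such a surface has $K_X^2\ge16$, with equality if it fibres over a curve of genus at least two. If it has no such fibration, Theorem C gives $b_2\ge28-6=22$. Hence $c_2=2-4q+b_2\ge8$. Since $\chi(\mathcal O_X)=2$, Noether's formula gives $K_X^2=24-c_2\le16$. ∎
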